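\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rk}[thm]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\W}{\mathbf W}
\newcommand{\Fb}{F_{\mathrm{bulk}}}

\title[The critical attraction of a half-space polymer]{First meetings and the critical attraction of a non-integrable half-space polymer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the stochastic heat equation on a half-line with an attractive wall of strength $a$ and a Gaussian noise of strength $\beta$ that is white in time and smooth in space. No exact solution of this model is known. The article has three parts. First, we prove an identity that trades the wall for a drift in the initial data, up to a correction carried by two polymers before their first meeting. Second, we estimate this correction by treating the gap between the polymers as a process killed at zero. Third, we deduce that Kardar's predictions for the location and shape of the depinning transition hold for weak smooth noise. The wall leaves the free energy exactly unchanged up to $a_c=\beta^2/2+O(\beta^3\log\frac1\beta)$. It raises the free energy by $(1+o(1))(a-a_c)^2/2$ as soon as $a-a_c\gg\beta^3\log\frac1\beta$.
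\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Context}

This paper connects three topics: directed polymers near an attractive wall, the duality between boundary conditions and initial data for half-space SPDE's, and pairs of paths stopped when they meet.

We start with the equation. Fix a smooth even probability density $\rho$, supported in $[-\frac12,\frac12]$ and non-increasing on $\R_+$. Then $R:=\rho*\rho$ is even, supported in $[-1,1]$, non-increasing on $\R_+$, and has integral one. Let $\xi$ be $\beta$ times the spatial convolution of $\rho$ with a space-time white noise, so that
$$\E[\xi(t,x)\xi(s,y)]=\beta^2\delta(t-s)R(x-y).$$
For $a\ge0$ we consider the It\^o equation
\begin{equation}\label{SHE}
\partial_tf=\tfrac12\partial_x^2f+f\xi\quad(x>0),\qquad \partial_xf_t(0)=-af_t(0),\qquad f_0=1_{[0,1]}.\tag{SHE}
\end{equation}
Its solution is the partition function of a reflected Brownian polymer that earns a reward $a$ per unit of local time at the wall. The Robin parameter of \cite{Par19} is $A=-a$. Define the free energy
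$$F(a):=\lim_{t\to\infty}\frac1t\,\E\log\int_0^\infty f_t(x)\,dx,$$
and let $\Fb$ be the free energy of the same equation on the whole line. One always has $F(a)\ge\Fb$, so we may define $v(a)\ge0$ and the \emph{critical attraction} $a_c$ by
$$F(a)=\Fb+\tfrac12v(a)^2,\qquad a_c:=\inf\{a\ge0:v(a)>0\}.$$
Without noise, $v(a)=a$ and $a_c=0$. Kardar \cite{Kar85} predicted that disorder in the bulk pulls the polymer off a weakly attractive wall. For white noise ($R=\delta_0$), his replica Bethe ansatz gives
\begin{equation}\label{kardar}
v(a)=\big(a-\tfrac12\beta^2\big)_+.
\end{equation}
This formula locates the transition and says that the free energy leaves its bulk value quadratically. The Bethe ansatz is unavailable once the noise has a positive correlation length. Our main result says that \eqref{kardar} survives nevertheless.

\begin{thm}\label{mr}
There exist $\beta_0,C>0$, depending only on $\rho$, such that for all $0<\beta\le\beta_0$ and all $a\ge0$,
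$$\big(a-\tfrac12\beta^2-\delta\big)_+\le v(a)\le\big(a-\tfrac12\beta^2+\delta\big)_+,\qquad\delta:=C\beta^2\big(\beta\log\tfrac1\beta+a\big).$$
In particular,
$$a_c=\tfrac12\beta^2+O\big(\beta^3\log\tfrac1\beta\big).$$
\end{thm}

The leading constant does not depend on $\rho$. The theorem also identifies the order parameter. Let $\ell_t(a)$ be the disorder average of the polymer's mean local time at the wall up to time $t$, divided by $t$.

\begin{cor}\label{cor}
If $\beta\le\beta_0$ and $0\le a<a_c$, then $\ell_t(a)\to0$. If $\beta\to0$ and $a=a(\beta)$ satisfies $a-a_c\gg\beta^3\log\frac1\beta$, then
$$F(a)-\Fb=(1+o(1))\tfrac12(a-a_c)^2,$$
and every limit point of $\ell_t(a)$ as $t\to\infty$ equals $(1+o(1))(a-a_c)$.
\end{cor}

Let us place these results in context. The transition is well understood for exactly solvable models. It was found in last-passage percolation by Baik and Rains \cite{BR01}. For the log-gamma polymer and the white-noise equation see \cite{IMS22,BW23,DZ24}, and for the critical scaling limit see \cite{DZ26}. For general weights, Ginsburg \cite{Gin24} proved that the polymer is pinned and has Gaussian fluctuations whenever its free energy exceeds the bulk value. That result does not say at which attraction this begins. To our knowledge, the critical point had not been located, even asymptotically, for any half-space polymer whose bulk is not solvable. The Brownian polymer in a smooth Gaussian environment is one of the standard examples of such a bulk \cite{BTV08}.

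The rescaling $(t,x)\mapsto(\beta^4t,\beta^2x)$ turns \eqref{SHE} into the white-noise equation with its noise mollified at scale $\beta^2$. So Theorem \ref{mr} says that the critical Robin parameter of the mollified equation tends to $-\frac12$. It is thus a weak-coupling universality theorem, like those for the disordered pinning model \cite{CTT17} and for the bulk free energy \cite{Nak19}. It does not follow from intermediate-disorder limits such as those of \cite{Wu20,Par19}. Even convergence of the rescaled free energies would only give $F(a)-\Fb=o(\beta^4)$ below $\frac12\beta^2$. To locate $a_c$ one must prove that these two unknown numbers are \emph{equal}.

This brings us to the method. One ingredient, the use of a drift to offset the wall, is suggested by work of Parekh \cite{Par19}. He showed that for white noise a Robin wall with parameter $A$ can be traded, in law, for a Dirichlet wall together with Brownian initial data of drift $-(A+\frac12)$. His proof rests on a symmetry of the log-gamma polymer, which has no analogue here. We carry out a related trade infinitesimally instead. We pair $f$ with a whole-line solution whose data have drift $-\theta$. All bulk terms cancel exactly, and what remains is a flux through the wall proportional to $a-\theta-K$. Here $K$ replaces the shift $\frac12$ in Parekh's identity. It is the mean impulse that two polymers exchange before they meet. As in \cite{Par19}, the work then goes into a half-line problem with an absorbing boundary, in our case for the gap between the two polymers. The estimates must be uniform after division by a possibly tiny probability, in our case that of touching the wall.

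Our second debt is to Gu and Quastel \cite{GQ24}. They observed that Gaussian integration by parts for $\partial_x\log Z$ produces an integral over two polymers which cancels after their first meeting. They used this to prove Brownian invariance for white noise, and Bona-Landry \cite{BL26} extended their method to the open KPZ equation. In those works the correlation length is sent to zero at a fixed time. We keep it fixed and need control for all times. The new ingredient is a one-sided bound on the drift of the gap that is uniform in the time horizon (Lemma \ref{drift}).

We do not determine the behavior of $F$ when $a\downarrow a_c$ at fixed $\beta$, that is, inside the window $a-a_c=O(\beta^3\log\frac1\beta)$. We also do not claim that this width is optimal.

\medskip\noindent
\textbf{Outline:} Section 2 states the flux identity and the estimates on the impulse, and deduces Theorem \ref{mr} from them. Section 3 studies the averaged law of two polymers. Section 4 proves the flux identity, and Section 5 proves the estimates on the impulse. The appendix contains a priori bounds on the free energies.

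\section{Main Results}

Throughout, $\beta\le\beta_0$ is small. Constants $C,C_0,C_1$ depend only on $\rho$. Constants $C'$ may also depend on $\beta$ and $a$, but never on the time horizon $T$. A prime on a function denotes its spatial derivative. For a path $\gamma$ on $[s,t]$ put
$$H_{s,t}(\gamma):=\int_s^t\xi(r,\gamma_r)\,dr-\tfrac12\beta^2R(0)(t-s).$$
These variables are jointly Gaussian, with $\E e^{H(\gamma)}=1$ and covariance $\beta^2\int R(\gamma_r-\tilde\gamma_r)\,dr$. By the Feynman--Kac formula, $f_t(x)$ is the mean of $e^{aL+H_{0,t}(\gamma)}f_0(\gamma_0)$. Here $\gamma$ is a reflected Brownian motion run backward in time from $(t,x)$, and $L$ is its Skorokhod local time at zero.

\begin{defn}[The mixed model]\label{mixed}
Fix $0<s\le T$ and $\theta\ge0$. Let $g(x)=g_{s,T}(x)$ be the mean of $e^{H_{s,T}(B)}$ over Brownian motions $B$ on $\R$ with $B_s=x$. Put
$$D:=\int_0^\infty f_s(x)e^{-\theta x}g(x)\,dx,\qquad\mu(x):=\frac{f_s(x)e^{-\theta x}g(x)}{D}\quad(x\ge0).$$
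Let $\mathbf P^\xi_{y,x}$ be the law of two Brownian paths $S,X$ on $[s,T]$, started from $y,x$ and reweighted by $e^{H(S)+H(X)}/(g(y)g(x))$. Let $Y:=X-S$ be their gap, and let $\tau$ be the first zero of $Y$ (with $\tau=\infty$ if there is none). The \emph{impulse} is
$$k(y,x):=\beta^2\,\mathbf E^\xi_{y,x}\int_s^{\tau\wedge T}|R'(Y_r)|\,dr,\qquad\bar k:=\int_0^\infty k(0,x)\mu(x)\,dx.$$
Finally, set
$$p(s,T):=\E[\mu(0)],\qquad I(s,T):=\E[\mu(0)\bar k].$$
\end{defn}

Thus $\mu$ is the density at time $s$ of a polymer that feels the wall before time $s$ and ignores it afterwards. The function $g$ is independent of $f_s$ and stationary in $x$. It has the law of the whole-line solution at time $T-s$ started from $1$. Write $m(T-s):=\E\log g_{s,T}(0)$. The following facts are proved in the appendix.

\begin{prop}\label{apriori}
\leavevmode
\begin{enumerate}
\item The limit $\Fb=\lim_{T\to\infty}m(T)/T$ exists, and for $T\ge2$,
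$$m(T)\ge\Fb T-C\beta\sqrt{T\log T}-C.$$
\item For each $s\le T$ there is a function $M\ge0$ of $g$ such that $\E M^2\le C\beta^2$ and $|\log g(x)-\log g(0)|\le Mx$ for all $x\ge0$.
\item The limit $F(a)$ exists and equals $\lim_{t\to\infty} t^{-1}\E\log\int_0^1f_t$. It is convex, non-decreasing, and at least $\Fb$.
\end{enumerate}
\end{prop}

The next statement is our version of the duality between the wall and the drift. It is exact for every $\beta$.

\begin{thm}[Flux identity]\label{flux}
Let $\Psi_T(s):=\E\log D+\frac12\theta^2(T-s)$. For $0<s_0<s_1\le T$,
$$\Psi_T(s_1)-\Psi_T(s_0)=\frac12\int_{s_0}^{s_1}\big[(a-\theta)\,p(s,T)-I(s,T)\big]\,ds.$$
\end{thm}

The ratio $I/p$ is the quantity $K$ of the introduction. Our main technical result says that it is close to $\frac12\beta^2$, however small $p$ may be. Set
$$\eta:=C_0\,\beta\log\tfrac1\beta,\qquad t_0:=\beta^{-2},\qquad T_0:=\beta^{-12},$$
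where $C_0\ge1$ is fixed in Lemma \ref{drift}. We take $\beta_0$ so small that $\beta\le\eta\le1$.

\begin{thm}[Size of the impulse]\label{imp}
Let $0\le\theta\le a$.
\begin{enumerate}
\item If $T-s\le T_0$, then $I(s,T)\le\frac12\beta^2e^\eta\,p(s,T)$.
\item If $t_0\le s\le T$, then
$$I(s,T)\ge\tfrac12\beta^2\big(1-C_1(\eta+a)\big)_+\,p(s,T)-e(s,T),$$
where $e\ge0$ and $\lim_{T\to\infty}\int_{t_0}^te(s,T)\,ds=0$ for every fixed $t$.
\end{enumerate}
\end{thm}

\begin{rk}
The two parts play different roles. An upper bound on $I$ gives a lower bound on $F(a)$, and there a small error per unit time is harmless, so a finite horizon suffices. A lower bound on $I$ must yield the equality $F(a)=\Fb$, so it has to hold as $T\to\infty$.
\end{rk}

\begin{proof}[Proof of Theorem \ref{mr}]
By Jensen's inequality, independence, and the stationarity of $g$,
\begin{equation}\label{jensen}
\Psi_T(s)\ge\E\log\int_0^\infty f_s(x)e^{-\theta x}dx+m(T-s)+\tfrac12\theta^2(T-s).
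\end{equation}

\emph{Upper bound.} Let $K_-:=\frac12\beta^2(1-C_1(\eta+a))_+$ and $\theta:=(a-K_-)_+$. Then $0\le\theta\le a$ and $a-\theta\le K_-$. For fixed $t>t_0$, Theorems \ref{flux} and \ref{imp}(2) give
$$\Psi_T(t)\le\Psi_T(t_0)+o(1)\qquad(T\to\infty).$$
The function $\E f_{t_0}$ has Gaussian decay, so $\log\int\E f_{t_0}(x)e^{Mx}dx\le C'(1+M^2)$. By Proposition \ref{apriori}(2) and Jensen's inequality in $f_{t_0}$,
$$\Psi_T(t_0)\le m(T-t_0)+\tfrac12\theta^2(T-t_0)+C'.$$
Combining this with \eqref{jensen} at $s=t$, we get
$$\E\log\int_0^1f_t\le\tfrac12\theta^2(t-t_0)+m(T-t_0)-m(T-t)+C'+o(1).$$
Since $m(T)/T\to\Fb$, we have $\liminf_{T\to\infty}[m(T-t_0)-m(T-t)]\le\Fb(t-t_0)$. Take this lower limit, divide by $t$, and let $t\to\infty$. This gives $F(a)\le\Fb+\frac12\theta^2$, that is, $v(a)\le(a-K_-)_+$.

\emph{Lower bound.} Let $\theta:=a-\frac12\beta^2e^\eta$. We may assume $\theta>0$. For $n\ge1$, apply Theorem \ref{flux} on $[nT_0,(n+1)T_0]$ with $T=(n+1)T_0$. The integrand is non-negative by Theorem \ref{imp}(1). Since $g_{T,T}=1$, inequality \eqref{jensen} gives
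$$\E\log\int_0^\infty f_{(n+1)T_0}e^{-\theta x}dx\ge\E\log\int_0^\infty f_{nT_0}e^{-\theta x}dx+m(T_0)+\tfrac12\theta^2T_0.$$
Summing over $n$ and using Proposition \ref{apriori}(1),
$$F(a)\ge\frac{m(T_0)}{T_0}+\frac{\theta^2}2\ge\Fb+\frac{\theta^2}2-C\beta^6.$$
Hence $v(a)\ge\theta-C\beta^3\ge a-\frac12\beta^2-C\beta^2\eta$.

The estimate for $a_c$ follows because $\delta=O(\beta^3\log\frac1\beta)$ when $a\le\beta^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The function $a\mapsto t^{-1}\E\log\int_0^\infty f_t$ is convex, has derivative $\ell_t(a)\ge0$, and converges to $F$. So the limit points of $\ell_t(a)$ are at most the right derivative of $F$ at $a$, and at least the left derivative if $a>0$. This proves the first claim. For the second, let $\Delta:=a-a_c$. Theorem \ref{mr} gives
$$F(a_c+x\Delta)-\Fb=\big(\tfrac12x^2+o(1)\big)\Delta^2\qquad\text{uniformly for }x\in[0,2].$$
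By convexity, both one-sided derivatives of $F$ at $a$ equal $(1+o(1))\Delta$.
\end{proof}

Let us explain where the constant $\frac12$ comes from. Suppose the gap $Y$ were a Brownian motion of variance $2$, started at $x\ge1$ and killed at zero. Its Green's function would equal $y$ at each $y\in[0,1]$, so the mean impulse would be
$$\beta^2\int_0^1y\,|R'(y)|\,dy=\beta^2\int_0^\infty R=\tfrac12\beta^2.$$
We must therefore show three things under the measure weighted by $\mu(0)$: the gap has a small drift, it does reach zero, and it rarely starts below $1$.

\section{Averaged measures on pairs of paths}

In this section time runs over $[0,T]$, and $\W_{y,x}$ denotes the law of, and the expectation over, two independent Brownian motions $S,X$ started from $y\le x$.

\begin{defn}\label{adm}
A positive functional $w$ of pairs of measurable paths is \emph{admissible} if it is continuously differentiable along bounded shifts of the paths and has the following two properties.
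\begin{itemize}
\item For any two pairs $\gamma,\tilde\gamma$,
\begin{equation}\label{lip}
|\log w(\gamma)-\log w(\tilde\gamma)|\le C\beta^2\int_0^T\min(1,|\gamma_r-\tilde\gamma_r|)\,dr.
\end{equation}
\item For every $r$, exchanging the two paths on $[r,T]$ does not change $w$.
\end{itemize}
We then put $\Phi(y,x):=\W_{y,x}[w]$ and $d\Q_{y,x}:=w\,d\W_{y,x}/\Phi(y,x)$.
\end{defn}

Polymers give admissible weights once the noise has been averaged out.

\begin{lem}\label{weights}
Let $\nu_1,\nu_2$ be nonzero finite measures on $\R$, and let $D_i:=\int g_{0,T}\,d\nu_i$. Then
$$w(S,X):=\E\big[e^{H(S)+H(X)}/(D_1D_2)\big]$$
is admissible, with a constant in \eqref{lip} that does not depend on $\nu_1,\nu_2,T$.
\end{lem}

\begin{proof}
Let $h(r,z):=\beta^2R(z-S_r)+\beta^2R(z-X_r)$. By the Cameron--Martin formula,
$$w(S,X)=\exp\Big(\beta^2\int_0^TR(X_r-S_r)\,dr\Big)\,\E\big[(D_1D_2)^{-1}(\xi+h)\big].$$
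This depends only on the unordered pairs $\{S_r,X_r\}$, and it is smooth along shifts. Replacing $h$ by $\tilde h$ changes each $\log D_i$ by at most $\int\sup_z|h-\tilde h|(r,z)\,dr$. Since $R$ is bounded and Lipschitz, \eqref{lip} follows.
\end{proof}

We will use two consequences of admissibility. First, exchanging the paths after $\tau$ preserves $\W_{y,x}$, by the strong Markov property, and it preserves $w$. So it preserves $\Q_{y,x}$. It changes the sign of $Y$ after $\tau$, whence
\begin{equation}\label{swap}
\Q_{y,x}[Y_t]=\Q_{y,x}[Y_t;\tau>t]\ge0.
\end{equation}
Second, condition on the paths outside a time interval of length $t$. By \eqref{lip}, their law inside the interval has a density in $[e^{-C\beta^2t},e^{C\beta^2t}]$ with respect to independent Brownian bridges. We call this the \emph{bridge property}.

\subsection{Drift estimates}

Given the paths up to time $r$, let $\Phi_r(y,x)$ be the Wiener mean of $w$ when they are continued from the points $y,x$ at time $r$. By the Clark--Ocone and Girsanov formulas, under $\Q$ one has
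\begin{equation}\label{sde}
dY_r=b_r\,dr+\sqrt2\,dB_r,\qquad b_r=\big[(\partial_x-\partial_y)\log\Phi_r\big](S_r,X_r),
\end{equation}
where $B$ is a standard Brownian motion.

\begin{lem}\label{drift}
If $C_0$ is large enough, the following hold for every admissible weight, whenever $Y_r\ge0$.
\begin{enumerate}
\item If $T-r\le T_0$, then $|b_r|\le\eta$.
\item For every $T$, one has $b_r\ge-\eta-\beta^2Y_r$.
\end{enumerate}
\end{lem}

\begin{proof}
For a fixed past, $w$ is an admissible functional of the future. So we may take $r=0$. Define the mean velocities
$$V_t:=\Q[Y_t-Y_0]/t,\qquad0<t\le T.$$
Let $\partial_\psi w$ be the derivative of $\lambda\mapsto w(S-\lambda\psi,X+\lambda\psi)$ at zero. Then $b_0=\W[\partial_1w]/\Phi$. Take $t_1:=\min(1,T)$ and $\psi(r):=\min(r/t_1,1)$. By \eqref{lip}, $|\partial_{1-\psi}w|\le C\beta^2w$. By integration by parts on Wiener space, $\W[\partial_\psi w]=\W[w\,(Y_{t_1}-Y_0)/t_1]$. Hence
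\begin{equation}\label{v1}
|b_0-V_{t_1}|\le C\beta^2.
\end{equation}

Next we use the following form of the entropy inequality. If $N$ is a centered Gaussian variable of variance $\sigma^2$, then its mean under any probability density bounded by $e^h$ is at most $\sigma\sqrt{2h}$ in absolute value. Let $t\le t'\le\min(2t,T)$, and condition on the paths outside $(0,t')$. Under the bridge law,
$$N:=\frac{Y_t-Y_0}t-\frac{Y_{t'}-Y_0}{t'}$$
is centered Gaussian with variance at most $2/t$. The bridge property allows $h=C\beta^2t$, so
\begin{equation}\label{v2}
|V_t-V_{t'}|\le C\beta.
\end{equation}
The same argument without conditioning, applied to $N=(Y_T-Y_0)/T$, gives $|V_T|\le C\beta$.

From \eqref{v1} and repeated use of \eqref{v2},
$$|b_0-V_t|\le C\beta\log(2+t),\qquad t_1\le t\le T.$$
If $T\le T_0$, take $t=T$ to obtain (1), and hence also (2). If $T>T_0$, take $t=\beta^{-2}$. Then $V_t\ge-\beta^2Y_0$ by \eqref{swap}, which gives (2).
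\end{proof}

The logarithm in this proof comes from a possible slow build-up of velocity over dyadic time scales. This does happen for minimizers in general bounded potentials \cite{KKS05}. The purpose of \eqref{swap} is to stop the sum over scales at $\beta^{-2}$, in the one direction that we need.

\begin{prop}\label{occ}
For an admissible weight, let $J:=\Q_{0,x}\big[\int_0^{\tau\wedge T}|R'(Y_r)|\,dr\big]$, where $x\ge0$.
\begin{enumerate}
\item If $T\le T_0$, then $J\le\frac12e^\eta$.
\item If $x\ge1$, then $J\ge\frac12e^{-2\eta}\,\Q_{0,x}(\tau\le T)$ for every $T$.
\end{enumerate}
\end{prop}

\begin{proof}
For $c\in\R$ define $\chi$ on $\R_+$ by
$$\chi(0)=0,\qquad\chi'(y)=\int_y^\infty|R'(z)|e^{c(z-y)}dz.$$
Then $\chi'\ge0$, $\chi'$ vanishes on $[1,\infty)$, and $\chi''=-|R'|-c\chi'$. Since $\int_y^\infty|R'|=R(y)$ and $\int_0^\infty R=\frac12$, the number $\chi(1)$ lies between $\frac12$ and $\frac12e^c$. It\^o's formula and \eqref{sde} give
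$$J=\chi(x)-\Q[\chi(Y_{\tau\wedge T})]+\Q\Big[\int_0^{\tau\wedge T}(b_r-c)\chi'(Y_r)\,dr\Big].$$
For (1), take $c=\eta$. The last term is non-positive by Lemma \ref{drift}(1), so $J\le\chi(1)$. For (2), take $c=-2\eta$. The last term is non-negative by Lemma \ref{drift}(2), since only $Y_r\le1$ contributes. Moreover $\chi(x)=\chi(1)$ and $\chi(Y_{\tau\wedge T})\le\chi(1)1_{\{\tau>T\}}$.
\end{proof}

Finally, we check that two polymers do meet.

\begin{prop}\label{meet}
For each $x\ge0$, $\ \E\,\mathbf P^\xi_{0,x}(\tau>T)\to0$ as $T\to\infty$.
\end{prop}

\begin{proof}
The measure $\Q:=\E\,\mathbf P^\xi_{0,x}$ comes from Lemma \ref{weights} with $\nu_1=\delta_0$ and $\nu_2=\delta_x$. By translation invariance, $X-x$ and $S$ have the same law under $\Q$, so $\Q[Y_r]=x$. By \eqref{swap} and Markov's inequality,
$$\Q(\tau>r,\ Y_r>N)\le x/N\qquad(N>0).$$
If $Y_r,Y_{r+1}\in(0,N]$, a Brownian bridge of variance $2$ between these values hits zero with probability $e^{-Y_rY_{r+1}}\ge e^{-N^2}$. So for $r+1\le T$ the bridge property gives
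\begin{align*}
\Q(r<\tau\le r+1)&\ge e^{-N^2-C}\,\Q\big(\tau>r,\ Y_r,Y_{r+1}\in(0,N]\big)\\
&\ge e^{-N^2-C}\big(\Q(\tau>T)-2x/N\big).
\end{align*}
Summing over $r=0,\dots,\lfloor T\rfloor-1$ yields $\Q(\tau>T)\le2x/N+e^{N^2+C}/\lfloor T\rfloor$. Let $T\to\infty$ and then $N\to\infty$.
\end{proof}

\section{The flux through the wall}

We return to Definition \ref{mixed}. At finite times, the partition functions below, their reciprocals and their spatial derivatives have moments of all orders, by the Feynman--Kac formula and Jensen's inequality. This justifies the interchanges of limits and expectations.

Write $\E_+$ for the expectation over the noise after time $s$, with the earlier noise held fixed. By Lemma \ref{weights}, with $\nu_1=\nu_2=f_s(x)e^{-\theta x}1_{\{x\ge0\}}dx$, the weight
\begin{equation}\label{wD}
w(S,X):=\E_+\big[e^{H(S)+H(X)}/D^2\big]
\end{equation}
is admissible on $[s,T]$. For this weight,
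$$\Phi(y,x)=\E_+\big[g(y)g(x)/D^2\big].$$
The first identity below is the calculation of Gu and Quastel \cite{GQ24}. The wall matters because every other polymer starts to the right of it, so all terms have a definite sign.

\begin{lem}\label{ibp}
For $x\ge0$,
\begin{align}
\E_+\big[g'(0)/D\big]&=-\E_+\big[g(0)\bar k/D\big],\label{ibp1}\\
\partial_y\Phi(0,x)&\ge-2\,\E_+\big[g(0)g(x)\bar k/D^2\big].\label{ibp2}
\end{align}
\end{lem}

\begin{proof}
Differentiating the Feynman--Kac formula shows that $g'(0)$ is the Wiener mean, over paths $S$ from $0$, of $N(S)e^{H(S)}$, where
$$N(S):=\int_s^T\partial_x\xi(r,S_r)\,dr.$$
For fixed paths, $N(S)$ is centered Gaussian and its covariance with $H(X)$ is $\beta^2\int R'(S_r-X_r)\,dr$. This vanishes for $X=S$. Hence Gaussian integration by parts \cite[Chapter 1]{Nua06} gives
$$\E_+[g'(0)G]=\E_+[g(0)\,\mathcal DG]$$
for $G=1/D$ and for $G=g(x)/D^2$. Here $\mathcal D$ obeys the product and chain rules, and
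$$\mathcal Dg(z)=g(z)\,\beta^2\,\mathbf E^\xi_{0,z}\int_s^TR'(S_r-X_r)\,dr.$$
Exchanging the paths after $\tau$ preserves $\mathbf P^\xi_{0,z}$, and $R'$ is odd. So the integral over $[\tau\wedge T,T]$ has mean zero. If $z\ge0$, then before $\tau$ we have $Y_r>0$ and $R'(S_r-X_r)=|R'(Y_r)|$. Therefore
$$\mathcal Dg(z)=g(z)k(0,z),\qquad\mathcal DD=D\bar k.$$
The choice $G=1/D$ gives \eqref{ibp1}. The other choice gives
$$\partial_y\Phi(0,x)=\E_+\big[g(0)g(x)\big(k(0,x)-2\bar k\big)/D^2\big],$$
and $k\ge0$ gives \eqref{ibp2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flux}]
Let $G_s(x)$ be the mean of $e^{H_{s,T}(B)-\theta B_T}$ over Brownian motions on $\R$ with $B_s=x$. Put $\langle f,G\rangle:=\int_0^\infty fG$.

First mollify $\xi$ in time, and let $U$ be the mollified noise minus $\frac12\beta^2R(0)$. The corresponding Feynman--Kac expressions solve
$$\partial_sf=\tfrac12f''+Uf,\qquad\partial_sG=-\tfrac12G''-UG.$$
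The terms containing $U$ cancel in the pairing. Green's formula and the boundary condition give
$$\frac d{ds}\langle f_s,G_s\rangle=\frac12\int_0^\infty(f_s''G_s-f_sG_s'')=\frac12f_s(0)\big(aG_s(0)+G_s'(0)\big).$$
Divide by $\langle f_s,G_s\rangle$, integrate, and take expectations. When the mollification is removed, the Feynman--Kac expressions for $f,G,G'$ converge in every $L^q$, and their negative moments stay bounded in the cases where we divide. We obtain, for the original noise,
\begin{equation}\label{green}
\E\log\langle f_s,G_s\rangle\Big|_{s_0}^{s_1}=\frac12\int_{s_0}^{s_1}\E\bigg[\frac{f_s(0)\big(aG_s(0)+G_s'(0)\big)}{\langle f_s,G_s\rangle}\bigg]ds.
\end{equation}

Now fix $s$. The sheared noise $\xi(r,z-\theta(r-s))$ has the same law as $\xi$. By Girsanov's theorem, the process $G_s$ therefore has the same law as
$$x\mapsto e^{-\theta x+\theta^2(T-s)/2}g_{s,T}(x).$$
Both processes are independent of $f_s$. So $\E\log\langle f_s,G_s\rangle=\Psi_T(s)$, and the integrand in \eqref{green} equals
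$$\E\big[f_s(0)\big((a-\theta)g(0)+g'(0)\big)/D\big].$$
By \eqref{ibp1}, this is $(a-\theta)p(s,T)-I(s,T)$.
\end{proof}

\section{Estimates on the impulse at the wall}

In this section we prove Theorem \ref{imp}. We write $p$ and $I$ for $p(s,T)$ and $I(s,T)$. Let $\Q_{0,x}$ be the measure associated with \eqref{wD}, and let $J(x)$ be the corresponding quantity in Proposition \ref{occ}. Then
\begin{equation}\label{pI}
\begin{aligned}
\E_+[\mu(0)\mu(x)]&=f_s(0)f_s(x)e^{-\theta x}\Phi(0,x),\\
\E_+[\mu(0)\mu(x)k(0,x)]&=\beta^2J(x)\,\E_+[\mu(0)\mu(x)].
\end{aligned}
\end{equation}
Integrating these two expressions over $x\ge0$ and averaging over the past gives $p$ and $I$.

\subsection{The initial gap}

Proposition \ref{occ}(2) needs the second polymer to start at distance at least $1$ from the wall. So we must bound
$$q:=\E\Big[\mu(0)\int_0^1\mu(x)\,dx\Big].$$
We begin with the noise-free form of the relation between Robin and Dirichlet walls. Let $P_t$ be the heat kernel on $\R$, and put $P_t^\pm(x,y):=P_t(x-y)\pm P_t(x+y)$. The Robin heat kernel is
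$$P^a_t(x,y)=P^+_t(x,y)+2a\int_0^\infty e^{az}P_t(x+y+z)\,dz.$$
An integration by parts in $z$ shows that, for $x,y\ge0$,
\begin{equation}\label{robin}
(\partial_x+a)P_t^a=\Big(a+\frac yt\Big)P_t^--\frac xtP_t^+\ge-\frac xtP_t^a.
\end{equation}

\begin{prop}\label{near}
If $s\ge t_0$ and $0\le\theta\le a$, then $q\le C(\eta+a)p+CI$.
\end{prop}

\begin{proof}
Let $\hat f:=P^a_{t_0}f_{s-t_0}$. This is what $f_s$ would be if the noise were switched off during $[s-t_0,s]$. Define
\begin{align*}
\varrho(x)&:=\E\big[f_s(0)\hat f(x)e^{-\theta x}g(0)g(x)/D^2\big],\\
\varrho_1(x)&:=\E\big[f_s(0)\hat f(x)e^{-\theta x}g(0)g(x)\bar k/D^2\big].
\end{align*}
Here $D$ and $\bar k$ are still defined using $f_s$.

We claim that $\varrho(x)$ and $\varrho_1(x)$ agree with $\E[\mu(0)\mu(x)]$ and $\E[\mu(0)\mu(x)\bar k]$, respectively, up to factors in $[C^{-1},C]$. In the latter two expectations, write the single factor $f_s(x)$ as the mean of
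$$e^{aL+H_{s-t_0,s}(\gamma)}f_{s-t_0}(\gamma_{s-t_0}).$$
For fixed $\gamma$, use the Cameron--Martin formula to remove $e^{H(\gamma)}$. This shifts the noise on $[s-t_0,s]$ by a function with values in $[0,\beta^2R(0)]$. The shift does not affect $f_{s-t_0}$, $g$ or $k$. It multiplies every value of $f_s$ by a factor in $[1,e^{R(0)}]$, because $\beta^2t_0=1$. Hence it changes $f_s(0)$, $D$ and $\bar k$ by bounded factors. Averaging over $\gamma$ produces $\hat f(x)$, which proves the claim. In particular,
\begin{equation}\label{comp}
q\le C\sup_{[0,1]}\varrho,\qquad\int_0^\infty\varrho\le Cp,\qquad\int_0^\infty\varrho_1\le CI.
\end{equation}

Next we show that $\varrho$ cannot decrease quickly. We have
$$\varrho(x)=\E\big[f_s(0)\hat f(x)e^{-\theta x}\Phi(0,x)\big].$$
By \eqref{robin}, $\hat f'\ge-(a+\beta^2x)\hat f$. By \eqref{sde}, Lemma \ref{drift}(2) at the initial time, and \eqref{ibp2},
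\begin{align*}
\partial_x\Phi(0,x)&\ge\partial_y\Phi(0,x)-(\eta+\beta^2x)\Phi(0,x)\\
&\ge-2\,\E_+\big[g(0)g(x)\bar k/D^2\big]-(\eta+\beta^2x)\Phi(0,x).
\end{align*}
Since $\theta\le a$, it follows that
$$\varrho'(x)\ge-(2a+\eta+2\beta^2x)\varrho(x)-2\varrho_1(x).$$
Integrating and using \eqref{comp}, we find for $0\le y\le1\le x\le\beta^{-1}$ that
$$\varrho(y)\le\varrho(x)+C(a+\eta+\beta)p+CI.$$
The average of $\varrho(x)$ over $[1,\beta^{-1}]$ is at most $C\beta p$. Since $\beta\le\eta$, the proposition follows from \eqref{comp}.
\end{proof}

\subsection{Bounds on the impulse}

\begin{proof}[Proof of Theorem \ref{imp}]
Part (1) is immediate from \eqref{pI} and Proposition \ref{occ}(1).

For part (2), put
$$e(s,T):=\E\Big[\mu(0)\int_0^\infty\mu(x)\,\mathbf P^\xi_{0,x}(\tau>T)\,dx\Big].$$
As in \eqref{pI},
$$\E_+\big[\mu(0)\mu(x)\mathbf P^\xi_{0,x}(\tau>T)\big]=\Q_{0,x}(\tau>T)\,\E_+[\mu(0)\mu(x)].$$
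Apply Proposition \ref{occ}(2) for $x\ge1$, and use $J\ge0$ for $x<1$. This gives
$$I\ge\tfrac12\beta^2e^{-2\eta}\big(p-q-e(s,T)\big).$$
Now insert Proposition \ref{near} and move the term containing $I$ to the left:
$$(1+C\beta^2)I\ge\tfrac12\beta^2e^{-2\eta}\big(1-C(\eta+a)\big)p-e(s,T).$$
Together with $I\ge0$, this is the stated inequality for a suitable $C_1$.

It remains to show that $e$ vanishes in the limit. Let $M$ be as in Proposition \ref{apriori}(2). Since $\int_0^1e^{-Mz}dz\ge1/(1+M)$,
\begin{equation}\label{mubound}
\mu(x)\le(1+M)\,e^{Mx+\theta}\,\frac{f_s(x)}{\min_{[0,1]}f_s}.
\end{equation}
The function $f_s$ does not depend on $T$ and is independent of $M$. The ratio $f_s(0)/\min_{[0,1]}f_s$ has all moments, uniformly in $s\in[t_0,t]$, because $f_s$, $1/f_s$ and $f_s'$ do. Hence $\mu(0)$ is bounded in $L^2$, uniformly in $s\in[t_0,t]$ and in $T\ge t$.

Fix $s$. The variable $M$ is tight as $T\to\infty$, and $\E f_s$ has Gaussian decay. So \eqref{mubound} shows that $\int_N^\infty\mu\to0$ in probability as $N\to\infty$, uniformly in $T$. It also shows that $\sup_{[0,N]}\mu$ is tight for each $N$. By Proposition \ref{meet} and bounded convergence, $\int_0^N\mathbf P^\xi_{0,x}(\tau>T)\,dx\to0$ in $L^1$. Therefore
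$$\int_0^\infty\mu(x)\,\mathbf P^\xi_{0,x}(\tau>T)\,dx\to0\quad\text{in probability as }T\to\infty.$$
This variable is at most one, so Cauchy--Schwarz gives $e(s,T)\to0$. Finally $e(s,T)\le\E\mu(0)$ is bounded on $[t_0,t]$, and bounded convergence completes the proof.
\end{proof}

\appendix

\section{A priori estimates and concentration of the free energy}

Here we prove Proposition \ref{apriori}. The arguments are standard; the rate in part (1) follows the usual route from concentration to approximate additivity, as in \cite{Ale97}. We use three facts about a partition function $Z$ over a time interval of length $t$, with deterministic weights or restrictions on the paths.
\begin{itemize}
\item The variable $\log Z$ is a $\beta\sqrt{R(0)t}$-Lipschitz function of the underlying white noise. So it has Gaussian concentration at that scale.
\item By Jensen's inequality, $Z/\E Z$ and its reciprocal have $L^q$ norm at most $e^{C(q)\beta^2t}$.
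\item By Jensen's inequality, switching off the noise during one unit of time changes $\E\log Z$ by at most $\frac12\beta^2R(0)$.
\end{itemize}

\begin{proof}[Proof of part (2)]
Let $u:=(\log g_{0,T})'$, which is a stationary process. It\^o's formula for the logarithm of the whole-line solution, together with $\E u'=0$, gives
$$\frac{dm}{dT}=\tfrac12\E u(0)^2-\tfrac12\beta^2R(0).$$
On the other hand $g_{0,T}(0)$ is a martingale in $T$, so $m$ is non-increasing. Hence
\begin{equation}\label{energy}
\E u(0)^2\le\beta^2R(0).
\end{equation}
Take $M:=\sup_{x>0}x^{-1}\int_0^x|u|$. The maximal ergodic inequality gives $\E M^2\le4\,\E u(0)^2$.
\end{proof}

\begin{proof}[Proof of part (1)]
By the Markov property and Jensen's inequality, $m$ is superadditive. It is also non-positive, so $\Fb$ exists.

Split the paths contributing to $g_{0,2T}(0)$ according to whether $|B_T|\le T$. This gives $g_{0,2T}(0)\le Z_1+Z_2$, where
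$$Z_1:=g_{0,T}(0)\max_{|y|\le T}g_{T,2T}(y),\qquad\|Z_2\|_2\le2e^{C\beta^2T-T/2}.$$
We have $\|1/Z_1\|_2\le e^{C\beta^2T}$. So for small $\beta$,
$$\E\log(1+Z_2/Z_1)\le\E[Z_2/Z_1]\le C.$$
By concentration, the maximum of $\log g_{T,2T}$ over the integers in $[-T,T]$ has mean at most $m(T)+C\beta\sqrt{T\log T}$. By \eqref{energy}, its largest oscillation over the $O(T)$ unit intervals involved has mean at most $C\beta\sqrt T$. Hence
$$m(2T)\le2m(T)+C\beta\sqrt{T\log T}+C.$$
Apply this with $2^jT$ in place of $T$, divide by $2^{j+1}$, and sum over $j\ge0$.
\end{proof}

\begin{proof}[Proof of part (3)]
Put $z(t):=\E\log\int_0^1f_t$. On $U\times U$, for any unit interval $U\subset\R_+$, the kernel $P_1^a$ is bounded below by a universal positive constant. Switching off the noise during $[s,s+1]$ therefore gives
$$z(s+t+1)\ge z(s)+z(t)-C.$$
Since $z(t)\le C't$, the limit of $z(t)/t$ exists.

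Now switch off the noise during $[t,t+1]$. By time reversal, $\int_0^1f_{2t+1}$ then has the law of $\langle f_t,P_1^a\tilde f_t\rangle$, where $\tilde f_t$ is an independent copy of $f_t$. So for every unit interval $U\subset\R_+$,
$$z(2t+1)\ge2\,\E\log\int_Uf_t-C.$$
If $N$ is large enough, the mass of $\E f_t$ beyond $Nt$ is at most $e^{-cN^2t}$ for large $t$. As in part (1), it then changes $\E\log\int_0^\infty f_t$ by a bounded amount. Concentration, applied to the $O(t)$ unit intervals in $[0,Nt]$, yields
$$z(t)\le\E\log\int_0^\infty f_t\le\tfrac12z(2t+1)+o(t).$$
So $F(a)$ exists and equals $\lim z(t)/t$. Convexity and monotonicity in $a$ are clear from the Feynman--Kac formula.

It remains to show that $F(a)\ge\Fb$. Let $g^\pm$ be the parts of $g_{0,T}(0)$ coming from paths with $\pm B_T\ge0$. They have the same law, and $g_{0,T}(0)\le2\max(g^+,g^-)$. Concentration gives
$$\E\log g^+\ge m(T)-C(1+\beta\sqrt T).$$
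Let $g^+_N$ be the part of $g^+$ coming from paths that stay above $-N$. Translates of these paths started in $[N,\infty)$ never touch the wall, and they end in $[N,\infty)$. So by Jensen's inequality and independence,
$$\E\log\int_N^\infty f_{t+T}\ge\E\log\int_N^\infty f_t+\E\log g_N^+.$$
Hence $F(a)\ge T^{-1}\E\log g^+_N$. Let $N\to\infty$ by monotone convergence, and then let $T\to\infty$.
\end{proof}

\end{document}
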